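# Large data quasilinear ultrahyperbolic Schrödinger equations down to the Lipschitz threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove large data local well-posedness for the general scalar quasilinear Schrödinger equation, with a metric of any signature, for $s>d/2+2$ and $d\ge2$. For quadratic interactions this is one derivative below the best previous results, including those for small data. We also weaken the decay assumption to one that corresponds to a weight $\langle x\rangle^{1/2+}$ instead of $\langle x\rangle^{d/2+}$. The initial metric is assumed nontrapping. If it is indefinite, $d\ge3$, and it is not $C^{1,1}$, we also assume uniqueness of certain null rays.

## 1. Introduction

Let $d\ge2$. For $u:[0,T]\times\mathbb R^d\to\mathbb C$, $T\le1$, and $U=(u,\nabla u)$, consider
$$i\partial_tu+\mathcal N(u)=f,\quad u(0)=u_0,\qquad \mathcal N(u)=g^{jk}(t,x,U)\partial_j\partial_ku+F(t,x,U).\tag{1.1}$$
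The functions $g,F$ are smooth in the real sense, and all their derivatives are bounded when $U=(u,p)\in\mathbb C\times\mathbb C^d$ is bounded. The matrix $g$ is real and symmetric, and $F(t,x,0)=0$. For some $\delta_0>0$ and a constant invertible matrix $g_\infty$ we assume
$$|g(t,x,0)-g_\infty|+|D_pF(t,x,0)|\lesssim\langle x\rangle^{-1-2\delta_0}.$$
By interpolation, all $x$-derivatives of these two functions are $O(\omega_0)$, where $\omega_0=\langle x\rangle^{-1-\delta_0}$.

Put $m=2$. If $g$ does not depend on $\nabla u$, one may instead take $m=1$. The equation is *cubic* if $D_Ug(t,x,0)=0$ and $D_U^2F(t,x,0)=0$.

### Previous results

Kenig, Ponce, Rolvung and Vega [1], following the elliptic case [2], solved (1.1) locally for nontrapping data with many derivatives and a large polynomial weight. Their equation is printed in divergence form. When the metric depends on $\nabla u$ we read it in the form (1.1), as the later literature does.

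For equations without explicit dependence on $(t,x)$, the best results I know are the following.

* Marzuola, Metcalfe and Tataru [3] proved well-posedness in their space $l^1H^s$ for $s>d/2+m+1$, and for cubic equations in $H^s$ for $s>d/2+m+1/2$. For large data they assumed ellipticity.
* Pineau and Taylor [4] removed ellipticity, with the same spaces and exponents. They state the cubic case in a remark. Shao and Zhou [5] gave a different approach, which does not lower these exponents.
* For cubic equations and small data, Ifrim and Tataru [6] and Ifrim, Pineau and Tataru [7] reached $s>d/2+m-1/2$ (with $F$ at most quadratic in $\nabla u$ if $m=1$). The large data version is conjectured in [7].
* For semilinear equations with quadratic derivative terms, Bejenaru and Tataru [8] reached $s>d/2+1$.

### Spaces

Fix a smooth radial $\varphi$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. The letters $\lambda,\mu,\nu$ denote elements of $\{1,2,4,\dots\}$. Put $S_\lambda=\varphi(D/\lambda)$ and $P_\lambda=S_\lambda-S_{\lambda/2}$, with $S_c=0$ for $c<1$. Given families $\mathcal J_\lambda$ of subsets of $\mathbb R^d$, define
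$$\|G\|_{\ell_\lambda E}=\sum_{J\in\mathcal J_\lambda}\|1_JG\|_E,\qquad \|u\|_{Z^s}^2=\sum_\lambda\lambda^{2s}\|P_\lambda u\|_{\ell_\lambda L^2}^2 .$$
We treat three settings together.

* **(S)** The equation is arbitrary. The family $\mathcal J_\lambda$ consists of the slabs $\{k\lambda\le x_j<(k+1)\lambda\}$, $1\le j\le d$, $k\in\mathbb Z$.
* **(C)** The equation is arbitrary and $m=2$. The family $\mathcal J_\lambda$ consists of the dyadic cubes of side $\lambda$, so $Z^s=l^1H^s$.
* **(H)** The equation is cubic and $\mathcal J_\lambda=\{\mathbb R^d\}$, so $Z^s=H^s$.

The slab space is strictly larger than $l^1H^s$. For instance, it contains $\langle x\rangle^{-\alpha}$ when $\alpha>(d+1)/2$, whereas $l^1H^s$ requires $\alpha>d$. By Cauchy–Schwarz, $\|G\|_{\ell_\lambda L^2}\lesssim\|\langle x/\lambda\rangle^aG\|_2$ for $a>1/2$. Hence in (S)
$$\|u\|_{Z^s}\lesssim\|u\|_{H^s}+\|\langle x\rangle^au\|_{H^{s-a}},\qquad a>1/2.\tag{1.2}$$
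The corresponding inequality for $l^1H^s$ requires $a>d/2$.

### Admissible data

Let $u_*\in Z^s$, $s>d/2+m$. Write the linearization of $\mathcal N$ at $t=0$, $u=u_*$ as
$$v\mapsto\partial_j(g_*^{jk}\partial_kv)+b_*\cdot\nabla v+\tilde b_*\cdot\nabla\bar v+\text{terms of order zero}.$$
Then $g_*\in C^1$, and $b_*,\tilde b_*$ are continuous. Let $H=g_*^{jk}\xi_j\xi_k$. A *ray* is an integral curve, defined on $\mathbb R$, of the bounded continuous vector field
$$V=2g_*\theta\cdot\nabla_x-\big(\nabla_xH-(\theta\cdot\nabla_xH)\theta\big)\cdot\nabla_\theta\qquad\text{on }S^*=\mathbb R^d_x\times S^{d-1}_\theta .$$
Rays are reparametrized bicharacteristics. At this regularity they need not be determined by their initial point.

We call $u_*$ **admissible** if:

* **(A1)** $g_*(x)$ is invertible for every $x$, and no ray is bounded;
* **(A2)** only one ray passes through each point where $H=0$ and $\tilde b_*\cdot\theta\ne0$.

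Condition (A1) is the usual nondegeneracy and nontrapping assumption. Condition (A2) holds automatically in each of the following cases.

* The metric $g_*$ is definite, or $\tilde b_*=0$.
* The metric $g_*$ is locally $C^{1,1}$. This includes the range $s>d/2+m+1$.
* $d=2$. Indeed $VH=2(\theta\cdot\nabla_xH)H$, so the set $\{H=0\}$ is invariant. Locally it is a $C^1$ graph $\theta=\theta(x)$, on which the ray equation is the $C^1$ equation $\dot x=2g_*(x)\theta(x)$.

### The result

The quantity $X_\sigma(u)$ below is a local-smoothing-type size of $u$, defined in (4.2).

**Theorem.** *Work in one of the settings (S), (C), (H). Let $d/2+m<r<s<s'$ with $r<d/2+m+1$, and let $u_*\in Z^s$ be admissible. There are $T_0,\rho_0>0$ such that the following holds whenever $T\le T_0$ and*
$$\|u_0-u_*\|_{Z^s}+\|f\|_{L^1(0,T;Z^s)}<\rho_0 .$$

1. *Equation (1.1) has a solution $u\in C([0,T];Z^s)$ with $X_s(u)<\infty$.*
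2. *It is the only solution in $C([0,T];Z^s)$ with $X_r(u)<\infty$. If $s>r+1$, it is the only solution in $C([0,T];Z^s)$.*
3. *The map $(u_0,f)\mapsto u$ is continuous from $Z^s\times L^1Z^s$ to $C([0,T];Z^s)$.*
4. *If $(u_0,f)\in Z^{s'}\times L^1Z^{s'}$, then $u\in C([0,T];Z^{s'})$.*

Any $f\in L^1Z^s$ is allowed after shrinking $T$. For the general equation ($m=2$) the comparison is as follows.

| | Previous best | This paper |
|---|---|---|
| Quadratic, small or large data | $s>d/2+3$ | $s>d/2+2$ |
| Quadratic, weight as in (1.2) | $a>d/2$ | $a>1/2$ |
| Cubic, large data | $s>d/2+5/2$ | $s>d/2+2$ |

For elliptic equations, and for all equations in dimension two, the theorem covers all nontrapping data. In the remaining cases it covers an open dense subset of them (Remark 6.2), which contains all those of regularity $s>d/2+m+1$. I do not know whether (A2) can be removed. I do not claim that the exponents are optimal, and for small cubic data [6, 7] go lower. As in [1], the unknown is scalar.

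### Method

We replace the local smoothing norms of [3, 4] by bilinear estimates coming from an interaction Morawetz identity. Such identities go back to [9, 10]. Their use for quasilinear flows, and for indefinite metrics, is due to [6, 7]. Combining them with local smoothing on slabs gives the trilinear estimate in Lemma 3.3, which accounts for the gain in the quadratic case.

The large part of the coefficients is handled by one positive commutator. It combines Doi's escape function [11], the even integrating factor of [1], the spatial truncation of [12, 4], and Chihara's normal form [13]. Since the flow cannot be differentiated, we build the symbols from approximate trajectories, as in converse Lyapunov theory [14, 15].

## 2. Notation and standard tools

Write $r=d/2+m+2\delta$ and $\sigma_0=r-1-\delta$. Let $(\kappa,\gamma)$ be $(1,\frac12)$, $(1,\frac d2)$, $(0,0)$ in the settings (S), (C), (H) respectively. Then
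$$\sigma_0>\max(1,\gamma+\tfrac12),\qquad r>\max(2,\gamma+1).\tag{2.1}$$
Implicit constants may depend on the equation, the exponents and $u_*$. We abbreviate $g^{jk}\partial_j\partial_k$ to $g\partial^2$.

**Frequency pieces.** For $\lambda\ge2$, use a rescaled partition of unity to split $P_\lambda$ into boundedly many multipliers $P_Q$. Their real symbols $p_Q$ are supported in balls $Q$ of radius $\lambda/1000$. For $\lambda=1$ use the single ball $Q=\{|\xi|\le2\}$. We call $\lambda$ the frequency of $Q$ and write $u_Q=P_Qu$. **The balls $Q,Q',Q''$ always have frequencies $\lambda,\mu,\nu$.** From now on we use the equivalent norm $\|u\|_{Z^\sigma}^2=\sum_Q\lambda^{2\sigma}\|u_Q\|^2_{\ell_\lambda L^2}$.

Call $Q,Q'$ *near* if $\operatorname{dist}(Q,Q')\le\max(\lambda,\mu)/100$, and *separated* otherwise. Near balls have frequencies within a factor $4$. If $Q,Q',Q''$ are pairwise near and $\lambda\ge8$, then
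$$|\xi\pm\xi'\pm\xi''|\ge\lambda/4\qquad(\xi\in Q,\ \xi'\in Q',\ \xi''\in Q'').\tag{2.2}$$

**Majorants.** Put
$$\phi_\lambda=\lambda^d\langle\lambda x\rangle^{-3d-6},\qquad\psi_\lambda=\lambda^d\langle\lambda x\rangle^{-d-4},\qquad u_Q^*=\phi_\lambda*|u_Q| .$$
Then $|\partial^\alpha u_Q|\lesssim\lambda^{|\alpha|}u_Q^*$. Also $u_Q^*$ is *$\lambda$-tempered*, meaning that $u_Q^*(x+y)\lesssim\langle\lambda y\rangle^Cu_Q^*(x)$.

We write $\Phi_\lambda=\lambda^d\Phi(\lambda\cdot)$, where $\Phi$ is positive, rapidly decreasing, and may change from line to line. A $\lambda$-tempered factor can be moved into or out of a convolution with $\Phi_\lambda$.

**Spatial sums.** For $e\ge0$ set $\{e\}_\lambda=\|e^{1/2}\|_{\ell_\lambda L^2_{t,x}}$. This quantity is subadditive, it dominates $\|e\|_{L^1}^{1/2}$, and $\{\Phi_\lambda*e\}_\lambda\lesssim\{e\}_\lambda$. Convolution with $\phi_\lambda$ is bounded on $\ell_\lambda L^q_tL^2_x$. Hölder's inequality gives
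$$\{G_1G_2\}_\lambda^2\le\|G_1\|_{\ell_\lambda L^qL^2}\|G_2\|_{\ell_\lambda L^{q'}L^2},\qquad\|G\|_{\ell_\lambda L^2}\lesssim\max(1,\mu/\lambda)^\gamma\|G\|_{\ell_\mu L^2}.\tag{2.3}$$
In the second inequality $L^2$ may be $L^2_x$ or $L^2_{t,x}$.

For $J\in\mathcal J_\lambda$ choose $\chi_J\approx\langle\operatorname{dist}(x,J)/\lambda\rangle^{-d-1}$ with spectrum in $\{|\xi|\le10^{-3}\}$ and $|\partial^\alpha\chi_J|\lesssim\lambda^{-|\alpha|}\chi_J$. Convolving with a nonnegative band-limited bump at scale $\lambda$ produces such a function. Then $\sum_J\|\chi_JG\|_E\approx\|G\|_{\ell_\lambda E}$ for Lebesgue norms $E$.

**Cited tools.** Besides the $S^k_{1,0}$ calculus, we use four standard facts; see [16, 17].

* **(F1)** *Sharp Gårding inequality.* If a matrix symbol $a\in S^k_{1,0}$ is Hermitian and nonnegative for large $\xi$, then $\operatorname{Re}(\operatorname{Op}(a)v,v)\ge-C\|v\|_{H^{(k-1)/2}}^2$.
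* **(F2)** *Bony's calculus.* Let $\tilde g$ be real, symmetric and Lipschitz, and let $\mathcal Tv=\sum_\mu\partial_j\big((S_{\mu/16}\tilde g^{jk})\partial_kP_\mu v\big)$. Then $\mathcal T$ has order $2$. For scalar $A\in\operatorname{Op}S^k_{1,0}$, the operator $A\mathcal T-\mathcal T^*A$ has order $k+1$. The corresponding Sobolev operator norms are $O(\|\tilde g\|_{W^{1,\infty}})$.
* **(F3)** $\sum_Q\lambda^{2\tau}\|\langle x\rangle^av_Q\|_2^2\approx\|\langle x\rangle^a\langle D\rangle^\tau v\|_2^2$ for all real $a,\tau$.
* **(F4)** If $\tau>0$ and $\|\partial^\alpha r_\mu\|_2\le\mu^{|\alpha|-\tau}c_\mu$ for $|\alpha|\le\tau+1$, then $\|\sum_\mu r_\mu\|_{H^\tau}\lesssim\|c\|_{\ell^2}$.

## 3. Estimates for waves

A *wave at $Q$* is an absolutely continuous $v:[0,T]\to L^2$ with spectrum within $10^{-3}$ of $Q$, together with a real symmetric matrix $\mathsf g(t,x)$ and functions $v^*,e\ge0$ such that
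$$|\partial^\alpha v|\lesssim\lambda^{|\alpha|}v^*\quad(|\alpha|\le4),\qquad (v^*)^2\lesssim\psi_\lambda*|v|^2,$$
$$|\nabla\mathsf g|\lesssim1,\qquad|\mathsf g-g_*|\le c_0+C/\lambda,$$
$$|(i\partial_t+\mathsf g\partial^2)v|\,v^*+(\lambda|\nabla\mathsf g|+|\partial_t\mathsf g|)(v^*)^2\lesssim e .$$
Here $c_0>0$ is a small constant, fixed in the proof of Lemma 3.2. In particular $\mathsf g$ is uniformly invertible for large $\lambda$. Put
$$[v]_0=\|v\|_{L^\infty L^2}+\|e\|_{L^1}^{1/2},\qquad[v]=\|v\|_{\ell_\lambda L^\infty L^2}+\{e\}_\lambda .$$

A wave is *standard* if its spectrum lies in $Q$ and $v^*=\phi_\lambda*|v|$. In that case $\chi_Jv$ is a wave, with majorant $\chi_Jv^*$ and density $\chi_J^2(e+(v^*)^2)$, because $[\mathsf g\partial^2,\chi_J]v=O(\chi_Jv^*)$. Thus
$$[v]_0+\sum_J[\chi_Jv]_0\lesssim[v].\tag{3.1}$$
In setting (C) this also holds with $J$ running over slabs.

Write $\partial^j=\mathsf g^{jk}\partial_k$, and define
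$$\mathsf M=|v|^2,\qquad\mathsf P^j=2\operatorname{Im}(\bar v\partial^jv),\qquad\mathsf E^{jk}=4\operatorname{Re}(\partial^jv\,\overline{\partial^kv})-\mathsf g^{jl}\mathsf g^{kn}\partial_l\partial_n\mathsf M .$$
Direct differentiation gives
$$\partial_t\mathsf M+\partial_j\mathsf P^j=O(e),\qquad\partial_t\mathsf P^j+\partial_k\big(\mathsf E^{jk}+O(e)\big)=O(\lambda e).\tag{3.2}$$
Indeed, these identities are exact when $\mathsf g$ is constant and $h:=(i\partial_t+\mathsf g\partial^2)v$ vanishes. In the second one, derivatives of $\mathsf g$ contribute $O((\lambda|\partial_t\mathsf g|+\lambda^2|\nabla\mathsf g|)(v^*)^2)$. The source contributes $-2\partial_k(\mathsf g^{jk}\operatorname{Re}\bar vh)+O(\lambda|h|v^*)$.

For a function $\omega(t,x)$ put
$$\|\omega\|_{\mathcal W}=\sum_{j=1}^d\sum_{k\in\mathbb Z}\omega_{jk},\qquad\omega_{jk}=\sup\{|\omega(t,x)|:0\le t\le T,\ k\le x_j<k+1\}.$$

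**Lemma 3.1.** *Every wave at $Q$ satisfies $\lambda\iint|\omega|(v^*)^2\lesssim\|\omega\|_{\mathcal W}[v]_0^2$.*

*Proof.* This is trivial for bounded $\lambda$, so let $\lambda$ be large. Differentiate $\int\arctan(x_j-k)\mathsf P^j\,dx$ using (3.2), and integrate the $\partial^2\mathsf M$ term by parts once. This gives
$$\iint\langle x_j-k\rangle^{-2}|\partial^jv|^2\lesssim\lambda[v]_0^2 .$$
The function $\tilde\omega=\min_j\sum_k\omega_{jk}\langle x_j-k\rangle^{-2}$ satisfies $|\omega|\lesssim\tilde\omega$ and $\tilde\omega(x+y)\lesssim\langle y\rangle^2\tilde\omega(x)$. Since $\lambda^2|v|^2\lesssim\Phi_\lambda*|\nabla v|^2$ and $\mathsf g$ is invertible,
$$\lambda^2\iint\tilde\omega(v^*)^2\lesssim\sum_j\iint\tilde\omega|\partial^jv|^2\lesssim\lambda\|\omega\|_{\mathcal W}[v]_0^2.\qquad\square$$

**Lemma 3.2.** *Let $v,z$ be waves at $Q,Q'$, possibly with different matrices $\mathsf g,\mathsf g'$. Then*
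$$\|v^*z^*\|_{L^2_{t,x}}^2\lesssim\mu^{d-1}\lambda^{-1}[v]_0^2[z]_0^2\quad\text{if }Q,Q'\text{ are separated},\tag{3.3}$$
$$\|v^*z^*\|_{L^2_{t,x}}^2\lesssim\mu^{d}\lambda^{-1}[v]_0^2[z]_0^2\quad\text{in all cases}.\tag{3.4}$$

*Proof.* We may assume $\mu\le\lambda$, since otherwise exchanging the waves gives stronger bounds. Bounded $\lambda$ is trivial, so let $\lambda$ be large. Normalize $[v]_0=[z]_0=1$.

Put $a(x)=\mu^{-1}\langle\mu x\rangle$ and $k(x)=\mu\langle\mu x\rangle^{-3}$. Then
$$\nabla^2a\ge k\,\mathrm{Id},\qquad|\nabla^la|\lesssim\mu^{l-1}\ \ (l\ge1),\qquad|\nabla^4a|\lesssim\mu^2k .$$
Below, the quantities attached to $v$ are evaluated at $x$. Those attached to $z$ are primed and evaluated at $y$. The functions $a,k$ are evaluated at $x-y$, and subscripts on $a$ denote derivatives. Let
$$I(t)=\iint a_j(\mathsf P^j\mathsf M'-\mathsf M\mathsf P'^j)\,dx\,dy=O(\lambda).$$
By (3.2), up to an error of size $O(\lambda)$ in $L^1_t$,
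$$\dot I=\iint a_{jk}\big(\mathsf E^{jk}\mathsf M'+\mathsf M\mathsf E'^{jk}-2\mathsf P^j\mathsf P'^k\big).$$
Set $\mathsf F^j=\partial^jv\,\bar z+v\,\overline{\partial'^jz}$. Since $2\bar v\partial^jv=\partial^j\mathsf M+i\mathsf P^j$, the integrand equals
$$4a_{jk}\mathsf F^j\overline{\mathsf F^k}-a_{jk}\big(\mathsf g^{jl}\mathsf g^{kn}\,\partial_l\partial_n\mathsf M\,\mathsf M'+2\mathsf g^{jl}\mathsf g'^{kn}\,\partial_l\mathsf M\,\partial_n\mathsf M'+\mathsf g'^{jl}\mathsf g'^{kn}\,\mathsf M\,\partial_l\partial_n\mathsf M'\big).$$
Integrate by parts twice in the last three terms. Terms in which a matrix is differentiated are bounded by $\lambda(e(z^*)^2+(v^*)^2e')$, and are not integrated by parts again. What remains is
$$-a_{jkln}(\mathsf g-\mathsf g')^{jl}(\mathsf g-\mathsf g')^{kn}\mathsf M\mathsf M' .$$
Moreover $\mathsf F=\mathsf g(\nabla_x+\nabla_y)(v\bar z)+(\mathsf g'-\mathsf g)v\nabla\bar z$. Therefore
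$$\iiint k\,|(\nabla_x+\nabla_y)(v\bar z)|^2\lesssim\lambda+\mu^2\iiint k\,|\mathsf g(x)-\mathsf g'(y)|^2|v|^2(z^*)^2 .\tag{3.5}$$

*Separated balls.* Let $\mathcal I=\iiint k|v|^2|z|^2<\infty$. By Plancherel's theorem with $x-y$ fixed, the left side of (3.5) is $\gtrsim\lambda^2\mathcal I$.

Where $|x-y|\ge c_0$ we have $\mu^2k\le c_0^{-3}$. Elsewhere $\mu^2|\mathsf g(x)-\mathsf g'(y)|^2\lesssim c_0^2\mu^2+1$. As $k*\psi_\mu\lesssim k$, the right side of (3.5) is
$$\lesssim\lambda+c_0^{-3}+(c_0^2\lambda^2+1)\mathcal I .$$
Fix $c_0$ small. For large $\lambda$ we get $\mathcal I\lesssim\lambda^{-1}$. Since $\psi_\lambda*\psi_\mu\lesssim\mu^{d-1}k$, this proves (3.3).

*Near balls.* Apply (3.5) with $z=v$ and $\mathsf g'=\mathsf g$. Since $\lambda^2k|x-y|^2\le\lambda$, its right side is $O(\lambda)$. For $G_y=v\,\bar v(\cdot-y)$, splitting at frequency $\lambda^{1/2}$ gives
$$\|G_y\|_{L^2_x}^2\lesssim\lambda^{d/2}\|G_y\|_{L^1_x}^2+\lambda^{-1}\|\nabla G_y\|_{L^2_x}^2 .$$
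Integrate against $(\psi_\lambda*\psi_\lambda)(y)\,dy\,dt$. We obtain $\|v^*\|_{L^4}^4\lesssim\lambda^{d/2}+\lambda^{d-1}\lesssim\lambda^{d-1}$, because $d\ge2$. The same holds for $z$, and Hölder's inequality gives (3.4). $\square$

**Lemma 3.3.** *Let $v,y,z$ be standard waves at $Q,Q',Q''$, and let $z_1,z_2$ be standard waves of frequencies $\nu_1,\nu_2$. Put $\Gamma=\max(1,\mu/\lambda)^\gamma(\lambda\mu)^{-1/2}[y][v]$. Then:*

1. $\{|\omega|y^*v^*\}_\lambda^2\lesssim\|\omega\|_{\mathcal W}\,\Gamma$.
2. $\{z_1^*z_2^*y^*v^*\}_\lambda^2\lesssim(\nu_1\nu_2)^{d/2}[z_1][z_2]\,\Gamma$.
3. *In settings (S) and (C), $\{z^*y^*v^*\}_\lambda^2\lesssim\nu^{d/2}[z]\,\Gamma$, unless $Q,Q',Q''$ are pairwise near.*

*Proof.* By (2.3), it suffices to factor each product as $G_1G_2$ and to estimate $\|G_1\|_{\ell_\mu L^2}\|G_2\|_{\ell_\lambda L^2}$. We do this by applying the preceding lemmas to $\chi_Jy$ and $\chi_Jv$ and summing with (3.1).

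For (1), take $G_1=|\omega|^{1/2}y^*$ and $G_2=|\omega|^{1/2}v^*$. For (2), take $G_1=z_1^*y^*$ and $G_2=z_2^*v^*$.

For (3) we first show that every wave $v$ at a ball $Q$ separated from $Q''$ satisfies
$$\iint z^*(v^*)^2\lesssim\nu^{d/2}\lambda^{-1}[z][v]_0^2 .\tag{3.6}$$
Assume $z\ne0$. For each slab $J$ of width $\nu$ put $c_J=\nu^{d/2-1}[\chi_Jz]_0>0$, and let $\omega(x)=\min_{J\ni x}c_J$. Then $\|\omega\|_{\mathcal W}\le\nu\sum_Jc_J\lesssim\nu^{d/2}[z]$, and
$$z^*\le\omega+\frac{(z^*)^2}{\omega}\lesssim\omega+\sum_J\frac{(\chi_Jz^*)^2}{c_J}.$$
Lemma 3.1 and (3.3) now give (3.6).

There are three cases.

* If $Q''$ is separated from both $Q$ and $Q'$, use (3.6) with $G_1=(z^*)^{1/2}y^*$ and $G_2=(z^*)^{1/2}v^*$.
* If $Q''$ is near $Q$ and separated from $Q'$, then $\nu\approx\lambda$. Use (3.3) with $G_1=z^*y^*$ and $G_2=v^*$. The opposite case is symmetric.
* If $Q''$ is near both, then $Q,Q'$ are separated and all three frequencies are comparable. Use (3.3) with $G_1=z^*$ and $G_2=y^*v^*$. $\square$

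## 4. The frequency-localized equation

As in [1], we add a viscosity $\varepsilon\in[0,1]$:
$$i\partial_tu+i\varepsilon\Delta^2u+\mathcal N(u)=f.\tag{4.1}$$
Let $u,u'$ be solutions with sources $f,f'$, and let $v=u-u'$. Define
$$g_\lambda=g(t,x,S_{\lambda/16}U),\qquad h_Q=(i\partial_t+i\varepsilon\Delta^2+g_\lambda\partial^2)v_Q,$$
$$e_Q=|h_Q|v_Q^*+\big(\varepsilon\lambda^4+\lambda|\nabla g_\lambda|+|\partial_tg_\lambda|\big)(v_Q^*)^2,$$
$$[v_Q]=\|v_Q\|_{\ell_\lambda L^\infty L^2}+\{e_Q\}_\lambda,\qquad X_\sigma(v)^2=\sum_Q\lambda^{2\sigma}[v_Q]^2 .\tag{4.2}$$
Taking $u'=f'=0$ defines $X_\sigma(u)$. The size of the data is
$$\mathcal D_\sigma^2=\sum_Q\lambda^{2\sigma}d_Q^2,\qquad d_Q=\|v_Q(0)\|_{\ell_\lambda L^2}+\|(f-f')_Q\|_{\ell_\lambda L^1L^2}.$$
By Minkowski's inequality, $\mathcal D_\sigma\le\|v(0)\|_{Z^\sigma}+\|f-f'\|_{L^1Z^\sigma}$.

Fix $M=2\|u_*\|_{Z^s}+8$. A solution $u\in C([0,T];H^r)$ is *controlled* if
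$$X_r(u)\le M,\qquad\|u_0-u_*\|_{Z^r}+\|f\|_{L^1Z^r}\le\rho\le1 .$$
We consider two situations.

* **(I)** $\varepsilon>0$, the solution $u\in C^1([0,T];\mathcal S)$ is controlled, $u'=f'=0$, and $\sigma\ge r$.
* **(II)** $\varepsilon=0$, both $u$ and $u'$ are controlled, and $\sigma=\sigma_0$.

**Proposition 4.1.** *In both situations $X_\sigma(v)\le C\mathcal D_\sigma$ when $T$ and $\rho$ are small enough. The constant and the required smallness depend only on the equation, the exponents and $u_*$.*

The proof ends in Section 7. We write $X=X_\sigma(v)$ and $\mathcal D=\mathcal D_\sigma$. Outside Section 6, $o(1)$ denotes a quantity tending to zero as $T,\rho\to0$, uniformly in the solutions and in $\varepsilon$.

Define the weights
$$W_\mu=\sum_{Q'':\,\nu\le\mu}\nu^m(u_{Q''}^*+u'^*_{Q''}),\qquad W=W_\infty,\qquad Y=\sum_{Q''}\nu^{m-1}v_{Q''}^*,$$
$$w_\mu=\omega_0+W_\mu^2+\kappa W_\mu,$$
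$$w_{QQ'}=\omega_0+W^2+\kappa{\sum}'\nu^m(u_{Q''}^*+u'^*_{Q''}),\qquad y_{QQ'}=WY+\kappa{\sum}'\nu^{m-1}v_{Q''}^* .$$
The sum $\sum'$ omits those $Q''$ for which $Q,Q',Q''$ are pairwise near.

Bernstein's inequality gives $W\lesssim1$ and $Y(t)\lesssim\|v(t)\|_{H^{\sigma_0}}$. The weight $w_\mu$ is $\mu$-tempered, and $w_{\lambda/16}\le w_{QQ}$. Fix $K$ much larger than $\sigma$ and $s$, and put $\vartheta=\min(1,\mu/\lambda)^K$.

**Lemma 4.2.** *For any solutions $u,u'$ bounded in $L^\infty H^r$,*
$$|h_Q-(f-f')_Q|\lesssim\sum_{Q'}\vartheta\,\Phi_\lambda*\big[(1+\mu w_{QQ'})v_{Q'}^*+\mu^2y_{QQ'}u'^*_{Q'}\big],\tag{4.3}$$
$$|g_\lambda-g_\infty|+|\nabla g_\lambda|\lesssim w_{\lambda/16},\qquad|\partial_tg_\lambda|\lesssim\lambda\Phi_\lambda*w_{QQ}+1+\varepsilon\lambda^3+\|f(t)\|_{H^r}.\tag{4.4}$$

*Proof.* Write $u_\mu=P_\mu u$, and let $u_\mu^*$ be the sum of the $u_{Q'}^*$ of frequency $\mu$. We use Meyer's telescoping argument. We have
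$$\mathcal N(S_\mu u)-\mathcal N(S_{\mu/2}u)=G_\mu\partial^2u_\mu+B_\mu U_\mu,\qquad G_\mu=g(t,x,S_{\mu/2}U),$$
$$B_\mu=\int_0^1\big[(\partial_j\partial_kS_\mu u)D_Ug^{jk}+D_UF\big](t,x,S_{\mu/2}U+\tau U_\mu)\,d\tau .$$
Write the real-linear map $B_\mu$ as $B_\mu U=B_\mu^0u+B_\mu^1\nabla u$. Summing in $\mu$ gives, with convergence in $L^2$,
$$\mathcal N(u)-\mathcal N(u')=\sum_\mu\big(G_\mu\partial^2v_\mu+B_\mu^1\nabla v_\mu+B_\mu^0v_\mu+E_\mu\big),\tag{4.5}$$
where $E_\mu=(G_\mu-G_\mu')\partial^2u_\mu'+(B_\mu-B_\mu')U_\mu'$.

The chain rule and Taylor's formula at $U=0$ give $|G_\mu-g_\infty|\lesssim w_\mu$ and
$$\begin{gathered}|\partial^\alpha\nabla G_\mu|+|\partial^\alpha B_\mu^1|\lesssim\mu^{|\alpha|}w_\mu,\qquad|\partial^\alpha B_\mu^0|\lesssim\mu^{|\alpha|}(1+\mu w_\mu),\\ |\partial^\alpha E_\mu|\lesssim\mu^{|\alpha|+2}(\kappa+W)\,Y\,u'^*_\mu .\end{gathered}\tag{4.6}$$
The first bound in (4.4) follows in the same way.

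*Proof of (4.3) with $\sum$ in place of $\sum'$.* For the last three terms of (4.5), use $|P_QG|\lesssim\Phi_\lambda*|G|$ if $\mu\ge\lambda$, and $|P_QG|\lesssim\lambda^{-K}\Phi_\lambda*|\nabla^KG|$ if $\mu<\lambda$.

For the first term, suppose first that $\mu\notin[\lambda/8,8\lambda]$. In $P_Q(G_\mu\partial^2v_\mu)$ we may then replace $G_\mu$ by $(1-\varphi(16D/\max(\lambda,\mu)))G_\mu$. By Taylor's formula and (4.6), this function is $O(\vartheta\mu^{-1}w_\mu)$.

The remaining $\mu$ contribute, after subtraction of $g_\lambda\partial^2v_Q$,
$$\sum_{\lambda/8\le\mu\le8\lambda}\Big(P_Q\big((G_\mu-g_\lambda)\partial^2v_\mu\big)+[P_Q,g_\lambda]\partial^2v_\mu\Big).$$
Here $|G_\mu-g_\lambda|\lesssim\lambda^{-1}w_\mu$. Also $|g_\lambda(x)-g_\lambda(y)|\lesssim|x-y|\langle\lambda(x-y)\rangle^Cw_{\lambda/16}(y)$. Both terms therefore have the required size.

*Removal of the near triples.* Let $\kappa=1$. The expression
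$$h_Q-(f-f')_Q=g_\lambda\partial^2v_Q-P_Q(\mathcal N(u)-\mathcal N(u'))$$
is linear in $(g,F)$. Split off the Taylor terms in $U$ of degree one in $g$ and degree two in $F$. The rest is cubic, so it obeys the bound with $\kappa=0$.

For the terms split off, $G_\mu,B_\mu,g_\lambda$ are real-linear in $u$, while $G_\mu-G_\mu'$ and $B_\mu-B_\mu'$ are real-linear in $v$. Decompose these coefficients into pieces $Q''$, and $v_\mu,u_\mu'$ into pieces $Q'$. The argument above bounds each contribution, with $\nu^mu_{Q''}^*$ in place of $w_\mu$ and $\nu^{m-1}v_{Q''}^*$ in place of $Y$.

If the three balls are pairwise near, then $u_{Q''}$ does not occur in $g_\lambda$. The contribution is a sum of terms $P_Q(c\,z_1z_2)$, where $c(t,x)\in C_b^\infty$ and $z_1,z_2$ have spectra in $\pm Q',\pm Q''$. For large $\lambda$, (2.2) allows us to replace $c$ by $(1-\varphi(16D/\lambda))c=O(\lambda^{-\infty})$. For every $\lambda$ the contribution is therefore $O(\Phi_\lambda*(v_{Q'}^*+v_{Q''}^*))$. This proves (4.3).

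*The time derivative.* We have $\partial_tg_\lambda=O(1)+D_Ug\cdot S_{\lambda/16}\partial_tU$, with $|D_Ug|\lesssim\kappa+W_{\lambda/16}$. Insert (4.1) and use
$$\mathcal N(u)-g_\infty\partial^2u=\begin{cases}D_uF(t,x,0)u+O(\omega_0+W^2),&m=2,\\ \operatorname{div}O(\omega_0+W^2)+O(1),&m=1.\end{cases}$$
The term $g_\infty\partial^2u$ contributes $O(\lambda w_{\lambda/16})$. The displayed terms contribute $O(1+\lambda\Phi_\lambda*(\omega_0+W^2))$. The viscosity and $f$ contribute $O(\varepsilon\lambda^3+\|f(t)\|_{H^r})$. $\square$

**First consequences.** Take $u'=0$ and bound the weights in (4.3) by constants. If $u$ is bounded in $L^\infty Z^\tau$, with $r\le\tau\le s$, then (2.1) and (2.3) give
$$\|h_Q\|_{\ell_\lambda L^1L^2}\lesssim\|f_Q\|_{\ell_\lambda L^1L^2}+T\lambda^{1-\tau}.\tag{4.7}$$
Thus a controlled solution has $\|\partial_tu_Q\|_{\ell_\lambda L^1L^2}\lesssim_QT+\rho$. It follows that
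$$\big\|\sup_t|u_Q(t)-P_Qu_*|\big\|_{\ell_\lambda L^2}\lesssim_QT+\rho,\qquad\sup_t\|u(t)-u_*\|_{C^m}=o(1).\tag{4.8}$$
The second statement uses the $H^r$ bound for the high frequencies.

For small $T,\rho$, the functions $u_Q$, $v_Q$ and, in (II), $u_Q'$ are therefore standard waves. Their sizes are those in (4.2).

In (II) we also get $\|v_Q\|_{\ell_\lambda L^\infty L^2}\lesssim\lambda^{-r}$, and both $\partial_tv_Q$ and $h_Q$ are $O(\lambda^{2-r})$ in $\ell_\lambda L^1L^2$. Hence $[v_Q]\lesssim\lambda^{1-r}$. In both situations, then, $X<\infty$, $v\in L^\infty H^{\sigma+1}$ and $\partial_tv\in L^1H^{\sigma-1}$. This justifies the energy identities below.

Finally, (4.3) gives $\|v_Q(T)\|_2\le d_Q+C_QTX$. Treating low and high frequencies separately, we get
$$\|v(T)\|_{H^{\sigma-1/2}}\le C\mathcal D+o(1)X.\tag{4.9}$$

## 5. The estimate modulo local energy

Put $L=\|\langle x\rangle^{-1}\langle D\rangle^{\sigma+1/2}v\|_{L^2_{t,x}}$. Lemma 3.1 and (F3) give
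$$L\le\|\langle x\rangle^{-3/4}\langle D\rangle^{\sigma+1/2}v\|_{L^2_{t,x}}\lesssim X.\tag{5.1}$$
Let $\zeta_R=\min(1,\langle x\rangle/R)$, which is $1$-tempered uniformly in $R\ge1$. Let
$$\tilde e_Q=|h_Q|v_Q^*+\big(1+\varepsilon\lambda^3+\lambda w_{\lambda/16}+|\partial_tg_\lambda|\big)(v_Q^*)^2 .$$

**Lemma 5.1.** *For each $\eta>0$ there is $C_\eta$ such that, for $T,\rho$ small and all $R\ge1$,*
$$\sum_Q\lambda^{2\sigma}\{\zeta_R\tilde e_Q\}_\lambda^2\le\eta X^2+C_\eta(R^{-1}L^2+\mathcal D^2).$$

*Proof.* Insert (4.3) and (4.4). The convolutions can be discarded because $\zeta_Rv_Q^*$ is $\lambda$-tempered.

By (2.3), the source $f-f'$ contributes $O(\mathcal DX)$. The terms with coefficient $1$ or $\|f(t)\|_{H^r}$ contribute $O((T+\rho)X^2)$. For the viscous term, use $\varepsilon\lambda^3\le\eta_1\varepsilon\lambda^4+\eta_1^{-3}$ with $\eta_1$ small.

It remains to estimate, in $\ell^2_Q$,
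$$\lambda^\sigma\sum_{Q'}\{\zeta_R\,\vartheta\mu\,w_{QQ'}v_{Q'}^*v_Q^*\}_\lambda\qquad\text{and}\qquad\lambda^\sigma\sum_{Q'}\{\vartheta\mu^2y_{QQ'}u'^*_{Q'}v_Q^*\}_\lambda .\tag{5.2}$$
In the notation of Lemma 3.3, the inequality $\sigma>\gamma+1/2$ gives
$$\lambda^{2\sigma}\vartheta\mu\,\Gamma\le\min(\mu/\lambda,\lambda/\mu)^c\,(\mu^\sigma[y])(\lambda^\sigma[v])$$
for some $c>0$. So the sums over $Q'$ are handled by Schur's test. We also have
$$\nu^{m+d/2}([u_{Q''}]+[u'_{Q''}])\lesssim\nu^{-2\delta},\qquad\nu^{m-1+d/2}[v_{Q''}]\le\nu^{-\delta}X .$$
So the sums defining the weights converge geometrically, also after taking square roots. Let $\Lambda$ be a large frequency.

*First expression in (5.2).* Bound $w_{QQ'}$ by the sum of $2w_\Lambda$, $2(W-W_\Lambda)^2$, and the part $\nu>\Lambda$ of $\kappa\sum'$. By Lemma 3.3(2) and (3), the last two contribute $O(\Lambda^{-\delta}X^2)$ to the squared norm.

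We claim that, for $R_1$ large and $T,\rho$ small,
$$\|1_{|x|>R_1}w_\Lambda\|_{\mathcal W}\le\Lambda^{-\delta}.\tag{5.3}$$
Let $I_k=\{k\le x_j<k+1\}$. For any function $\Theta(x)$,
$$\sup_{I_k}\phi_\nu*|\Theta|\lesssim_\nu\sum_l\langle k-l\rangle^{-2}\|\Theta\|_{L^2(I_l)} .$$
Hence $\|(\phi_\nu*|\Theta|)^2\|_{\mathcal W}\lesssim_\nu\|\Theta\|_2^2$ and $\kappa\|\phi_\nu*|\Theta|\|_{\mathcal W}\lesssim_\nu\|\Theta\|_{\ell_\nu L^2}$. By (4.8), $w_\Lambda$ is therefore bounded by a fixed element of $\mathcal W$ that vanishes at infinity, plus a function that is $o(1)$ in $\mathcal W$. Dominated convergence gives (5.3).

By Lemma 3.3(1), the part of $w_\Lambda$ in $|x|>R_1$ contributes $O(\Lambda^{-\delta}X^2)$. On $|x|\le R_1$ we have $\zeta_Rw_\Lambda\lesssim R_1/R$, and only $O_{R_1}(1)$ sets $J$ meet this ball. By Cauchy–Schwarz, Schur's test and (F3), this part contributes $O_{R_1}(R^{-1}L^2)$.

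*Second expression in (5.2).* It occurs only in (II), where $\mu^{\sigma+1}[u'_{Q'}]\le M\mu^{-\delta}$. By Lemma 3.3(2) and (3), the frequencies $\mu>\Lambda$ contribute $O(\Lambda^{-\delta}X^2)$. For $\mu\le\Lambda$, use $y_{QQ'}\lesssim X$ and (2.3) to get $O_\Lambda(TX^2)$.

To finish, choose $\Lambda$, then $R_1$, then $T$ and $\rho$. $\square$

The function $z=\chi_Jv_Q$ satisfies
$$(i\partial_t+i\varepsilon\Delta^2+\partial_jg_\lambda^{jk}\partial_k)z=\chi_Jh_Q+O\big((1+\varepsilon\lambda^2+\lambda|\nabla g_\lambda|)\chi_Jv_Q^*\big).\tag{5.4}$$
Also $\varepsilon\lambda^4\|\chi_Jv_Q^*\|_2^2\lesssim\varepsilon\|\Delta z\|_2^2+\|z\|_2^2$. The $L^2$ energy identity for (5.4), summed over $J$, therefore yields
$$[v_Q]\lesssim d_Q+\{\tilde e_Q\}_\lambda .$$
Apply Lemma 5.1 with $R=1$ and a fixed small $\eta$. We obtain
$$X^2\le C_*(L^2+\mathcal D^2),\tag{5.5}$$
where $C_*$ is fixed from now on.

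## 6. Construction of the symbol

Let $\omega_*=|g_*-g_\infty|+|\nabla g_*|+|b_*|+|\tilde b_*|+\langle x\rangle^{-2}$. This function is continuous and tends to zero at infinity. Moreover,
$$\omega_*\in L^1_{x_j}L^\infty_{x'}\quad\text{for each }j,\tag{6.1}$$
where $x'$ denotes the other variables. Indeed, $\omega_*\lesssim\langle x\rangle^{-2}+\omega_0+W^2+\kappa W$, with $W$ formed from $u_*$. Bernstein's inequality in $x'$ gives
$$\|u_Q^*\|_{L^2_{x_j}L^\infty_{x'}}\lesssim\lambda^{(d-1)/2}\|u_Q\|_2,\qquad\kappa\|u_Q^*\|_{L^1_{x_j}L^\infty_{x'}}\lesssim\lambda^{d/2}\|u_Q\|_{\ell_\lambda L^2},$$
and (6.1) follows by summation.

**Lemma 6.1.** *For each $R$ there is $\tau_R$ such that every ray with $|x(0)|\le R$ satisfies $|x(\tau)|>R$ for $|\tau|\ge\tau_R$. Moreover, $\int_{\mathbb R}\omega_*(x(\tau))\,d\tau$ is bounded uniformly over all rays.*

*Proof.* It suffices to take $R$ large. By (6.1) and dominated convergence, $1_{|x|\ge R}\,\omega_*$ is then small in $L^\infty$ and in each $L^1_{x_j}L^\infty_{x'}$.

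Consider an arc of a ray in $|x|\ge R$, having direction $\theta_0$ at some point. Choose $j$ with $|(g_\infty\theta_0)_j|\gtrsim1$. As long as $\theta$ is close to $\theta_0$, we have $|\dot x_j|\gtrsim1$, so $\int\omega_*\,d\tau$ is small. Since $|\dot\theta|\lesssim\omega_*$, a continuity argument shows that this persists on the whole arc. In particular, $\dot x$ stays close to $2g_\infty\theta_0$ there.

It follows that a segment of a ray with both endpoints in $|x|\le R$ stays in $|x|\le7R$. If such segments could be arbitrarily long, the Arzelà–Ascoli theorem would give a bounded ray, contrary to (A1). This proves the first assertion.

Each ray thus consists of at most one segment of bounded duration and at most two exterior arcs. This proves the second assertion. $\square$

**Remark 6.2.** The radius $R$ in this proof can be chosen locally uniformly in $u_*\in Z^s$, and every bounded ray lies in $|x|\le7R$. By Arzelà–Ascoli, (A1) is therefore an open condition. Schwartz functions are dense in $Z^s$ and satisfy (A2). This proves the density statement in the introduction.

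In the rest of this section, $o(1)$ refers to the limit $l\to\infty$.

**Lemma 6.3.** *Let $\beta\in C_c(S^*)$ be real and let $\mathcal K\subset S^*$ be compact. There is a uniformly bounded sequence $p_l\in C^\infty(S^*)$ with the following properties.*

1. *$Vp_l\ge\beta-o(1)$ uniformly on $\mathcal K$.*
2. *Suppose that, along a subsequence, $z_l\in\mathcal K$, $z_l\to z$ and $p_l(z_l)\to c$. Then $c=\int_{-\infty}^0\beta(\mathbf z(\tau))\,d\tau$ for some ray $\mathbf z$ with $\mathbf z(0)=z$.*

*Proof.* Extend $V$ and $\beta$ to bounded uniformly continuous functions on $\mathbb R^{2d}$, using homogeneity of degree zero and a cutoff in $|\theta|$. The extended field preserves $|\theta|$. Choose $R$ with $\mathcal K\cup\operatorname{supp}\beta\subset\{|x|\le R-1\}$, and put $\tau_*=\tau_R+1$.

Let $\tilde p_l(z)$ be the maximum of $\int_{-\tau_*}^0\beta(\mathbf z)\,d\tau$ over Lipschitz curves in $\mathbb R^{2d}$ with
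$$\mathbf z(0)=z,\qquad|\dot{\mathbf z}-V(\mathbf z)|\le1/l\quad\text{a.e.}$$
Such curves exist by Peano's theorem. By Arzelà–Ascoli, the maximum is attained and $\tilde p_l$ is upper semicontinuous. Also, as $l\to\infty$, such curves ending within $1/l$ of $\mathcal K$ have subsequences converging to rays. This gives (2) for $\tilde p_l$, even when $z_l$ is only within $1/l$ of $\mathcal K$. It also shows that, for large $l$, $\beta$ vanishes on these curves for $\tau\le-\tau_*+1$.

Let $z\in\mathcal K$, and let $|y|$ and $\tau>0$ be small depending on $l$. Take a maximizing curve for $z-y$. Append the straight segment with velocity $V(z)$ and duration $\tau$, and delete the initial piece of duration $\tau$. The new curve is allowed, so
$$\tilde p_l(z-y+\tau V(z))-\tilde p_l(z-y)\ge\tau(\beta(z)-1/l).$$
Let $p_l$ be the convolution of $\tilde p_l$ with a nonnegative mollifier of sufficiently small support. Averaging in $y$ and letting $\tau\to0$ gives (1). Property (2) passes to $p_l$: the backward integrals in (2) form a compact interval, because the set of solutions through $z$ on $[-\tau_*,0]$ is compact and connected (the Hukuhara–Kneser theorem [19]). $\square$

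Write $\check a(x,\theta)=a(x,-\theta)$ and $a_{\rm odd}=(a-\check a)/2$. Note that $V\check a=-(Va)^\vee$. From now on let
$$\beta=-2\sigma\,\theta\cdot\nabla_xH-2\operatorname{Re}b_*\cdot\theta .$$
This function is odd in $\theta$.

We also need a symbol supported far from the origin. Let $\mathsf c$ be the cosine of the angle between $x$ and $g_\infty\theta$. Let $\Psi(\tau)=e^{-1/\tau}$ for $\tau>0$ and $\Psi(\tau)=0$ otherwise. Put
$$a^R=\Psi\big(\tfrac12-R/|x|-\mathsf c\big),\qquad V_\infty=2g_\infty\theta\cdot\nabla_x .$$
Then $a^R\ge0$ is supported in $|x|\ge2R/3$, and its derivatives are bounded uniformly in $R\ge1$. We compute
$$V_\infty a^R=\frac{2|g_\infty\theta|}{|x|}\Big(\frac{\mathsf cR}{|x|}-1+\mathsf c^2\Big)\Psi' .$$
On the support of $a^R$, either $\mathsf c\le0$, or both $\mathsf c$ and $R/|x|$ lie in $[0,\frac12]$. Therefore
$$V_\infty a^R\le0,\qquad-V_\infty a^R\gtrsim R^{-1}\ \text{ where }4R\le|x|\le8R\text{ and }\mathsf c\le\tfrac18 .\tag{6.2}$$

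**Lemma 6.4.** *There is a constant $K_0$, independent of $R$, with the following property. For every large $R$ there are $a,n\in C_c^\infty(S^*)$, with $a\ge0$ and $n$ complex and even in $\theta$, such that*
$$Va+\beta a+2|a_{\rm odd}\,\tilde b_*\cdot\theta-iHn|+K_0V_\infty a^R\le-\langle x\rangle^{-2}+R^{-1/2}\langle x\rangle^{-3/2}.\tag{6.3}$$

*Proof.* Let $\mathcal K=\{|x|\le8R\}$, and let $\chi_0(x)\in[0,1]$ be a cutoff equal to $1$ on $\mathcal K$. Choose $C_1$ with $|\beta|+2|\tilde b_*|+\langle x\rangle^{-2}\le C_1\omega_*$. We suppress the index $l$, which will be large.

Apply Lemma 6.3 to $2C_1\chi_0\omega_*$ and take odd parts. This gives an odd function $p$ with $Vp\ge C_1\omega_*$ on $\mathcal K$.

Apply Lemma 6.3 to $\pm\chi_0\beta$ to obtain $p_\pm$, and put $q=(\check p_--p_+)/2$. Since $\beta$ is odd,
$$Vq\le-\beta+o(1)\quad\text{on }\mathcal K .$$
By Lemmas 6.1 and 6.3(2), $|p|,|q|\le C_2$ on $\mathcal K$ for large $l$, with $C_2$ independent of $R$.

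Next we claim that
$$(q-\check q)\,\tilde b_*\cdot\theta\to0\quad\text{uniformly on }\mathcal K\cap\{H=0\}.\tag{6.4}$$
Since $q-\check q=-(p_++p_-)_{\rm odd}$, it suffices to prove this with $p_++p_-$ in place of $q-\check q$. Let $z_l\to z$ in this compact set. If $\tilde b_*\cdot\theta=0$ at $z$, boundedness suffices. Otherwise (A2) and Lemma 6.3(2) show that $p_+(z_l)$ and $p_-(z_l)$ have opposite limits. This proves (6.4), and it is the only use of (A2).

Put $a_0=e^{2C_2+q}-\sinh p$. On $\mathcal K$ we have $0\le a_0\lesssim1$ and
$$Va_0+\beta a_0\le o(1)-(Vp-|\beta|)\cosh p\le o(1)-2|\tilde b_*|\cosh p-\langle x\rangle^{-2}.$$
Let $a=\chi_Ra_0$, where $\chi_R=\chi(|x|/R)$ and $\chi$ is nonincreasing, equal to $1$ on $[0,4]$, and supported in $[0,8)$. Then
$$a_{\rm odd}\,\tilde b_*\cdot\theta=-\chi_R\sinh p\;\tilde b_*\cdot\theta+c_1 .$$
Here $c_1$ is even and continuous, and it is $o(1)$ on $\{H=0\}$ by (6.4). Choose $n$ to be a smooth even approximation, supported in $\mathcal K$, of $-ic_1H/(H^2+\tau)$ with $\tau>0$ small. Then $|c_1-iHn|=o(1)$.

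Finally, $a_0V\chi_R$ is $O(R^{-1})$ and is supported in $4R\le|x|\le8R$. For large $R$ it is nonpositive where $\mathsf c\ge1/8$. By (6.2), $a_0V\chi_R+K_0V_\infty a^R\le0$ for some $K_0$ independent of $R$.

The left side of (6.3) is thus at most $-\chi_R\langle x\rangle^{-2}+o(1)1_{\mathcal K}$. For large $l$ this implies (6.3). $\square$

## 7. The local energy estimate

We prove that for every $\eta>0$, when $T,\rho$ are small enough,
$$L^2\le C\eta X^2+C_\eta'\mathcal D^2,\tag{7.1}$$
with $C$ independent of $\eta$. Together with (5.5), this proves Proposition 4.1.

Choose $R$ large, with $R^{-1/2}\le\eta$ and $C_\eta R^{-1}\le\eta$, where $C_\eta$ is from Lemma 5.1. Take $a,n$ from Lemma 6.4. Let $\chi_1,\chi\in C_c^\infty(\mathbb R^d)$ be real, with $\chi_1=1$ near the $x$-supports of $a$ and $n$, and $\chi=1$ near $\operatorname{supp}\chi_1$. With $\theta=\xi/|\xi|$ and the symbols cut off near $\xi=0$, define
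$$A=\chi_1\operatorname{Op}^w(|\xi|^{2\sigma}a)\chi_1,\qquad B=\chi_1\operatorname{Op}^w(|\xi|^{2\sigma-1}n)\chi_1,$$
$$\tilde A=K_1\sum_{Q:\,\lambda\ge2}\lambda^{2\sigma}P_Q\,a^R(x,D/|D|)\,P_Q .$$
The principal symbol of $\tilde A$ is $\pi(\xi)a^R$, where $\pi=K_1\sum\lambda^{2\sigma}p_Q^2$. Choose $K_1$, independent of $R$, so that $\pi\ge K_0|\xi|^{2\sigma}$ for $|\xi|\ge2$.

Our energy is
$$\mathcal E(t)=\operatorname{Re}\big[(Av,v)+(B\bar v,v)+(\tilde Av,v)\big].$$
By (F1) and (4.9),
$$\mathcal E(0)-\mathcal E(T)\le C_R\big(\mathcal D^2+\|v(T)\|_{H^{\sigma-1/2}}^2\big)\le C_R\mathcal D^2+o(1)X^2.\tag{7.2}$$
We now bound $\int_0^T\dot{\mathcal E}\,dt$ from above.

**Step 1: viscosity.** By (F1), its contribution is at most $C_R\varepsilon\|v\|_{L^2H^{\sigma+3/2}}^2$. Since $\varepsilon\|v\|_{L^2H^{\sigma+2}}^2\lesssim X^2$, interpolation bounds this by $C_RT^{1/4}X^2$.

**Step 2: the term with $\tilde A$.** Let $A_Q=a^R(x,D/|D|)\tilde P_\lambda$, where $\tilde P_\lambda$ is a slightly enlarged annular multiplier. Its kernel has the form $k(x,x-y)$, with
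$$|\partial_x^\alpha k(x,z)|\lesssim\zeta_R(x)\Phi_\lambda(z)$$
uniformly in $R$. Put $G=g_\lambda-g_\infty$. Apart from viscosity,
$$\partial_tv_Q=ig_\infty\partial^2v_Q+iG\partial^2v_Q-ih_Q .$$
By (4.4) and the kernel bound,
$$A_Q(G\partial^2v_Q)=G\partial^2A_Qv_Q+O(\zeta_R\lambda w_{\lambda/16}v_Q^*).$$
There are two terms containing $G$ in $\partial_t(A_Qv_Q,v_Q)$. After one integration by parts in each, their leading parts cancel. What remains of them, together with the terms containing $h_Q$, is $O(\int\zeta_R\tilde e_Q\,dx)$.

By Lemma 5.1, (5.1) and the choice of $R$, these errors total at most $C\eta X^2+CC_\eta\mathcal D^2$. The terms with $g_\infty$ give a quadratic form in $v$ with principal symbol $\pi(\xi)|\xi|V_\infty a^R$.

**Step 3: the terms with $A$ and $B$.** The source $f-f'$ contributes $O_R(\mathcal DX)$. Only the values of $\mathcal N(u)-\mathcal N(u')$ on $\operatorname{supp}\chi_1$ matter. We may therefore apply (4.5) to $\chi u$, $\chi u'$ and $z=\chi v$. In this step we compute $g_*,b_*,\tilde b_*$ from $\chi u_*$, which does not change them near $\operatorname{supp}\chi_1$.

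For small $\eta_1>0$, choose $g^\sharp,b^\sharp,\tilde b^\sharp\in C_b^\infty$, with $g^\sharp$ real and symmetric, such that
$$\|g^\sharp-g_*\|_{C^1}+\|b^\sharp-b_*\|_\infty+\|\tilde b^\sharp-\tilde b_*\|_\infty\le\eta_1 .$$
The functions $a,n$ are fixed and compactly supported. So for small $\eta_1$, inequality (6.3) holds for the smooth coefficients, with $2R^{-1/2}$ in place of $R^{-1/2}$.

Let $\tilde g=g(t,x,\chi u,\nabla(\chi u))-g^\sharp$. By (4.8), $\|\tilde g\|_{W^{1,\infty}}\le2\eta_1$ for small $T,\rho$. With $\mathcal T$ as in (F2), identity (4.5) becomes
$$\mathcal N(\chi u)-\mathcal N(\chi u')=\mathcal L^\sharp z+\mathcal Tz+\sum_\mu(r_\mu+E_\mu),$$
where $\mathcal L^\sharp z=\partial_j(g^{\sharp jk}\partial_kz)+b^\sharp\cdot\nabla z+\tilde b^\sharp\cdot\nabla\bar z$ and
$$\begin{aligned}r_\mu={}&(G_\mu-g^\sharp-S_{\mu/16}\tilde g)\partial^2z_\mu+B_\mu^0z_\mu\\&+\big[B_\mu^1\nabla z_\mu-\partial_j(g^\sharp+S_{\mu/16}\tilde g)^{jk}\partial_kz_\mu-b^\sharp\cdot\nabla z_\mu-\tilde b^\sharp\cdot\nabla\bar z_\mu\big].\end{aligned}$$

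Since $u$ is bounded in $C^{m+\delta}$, the coefficients in $r_\mu$ obey the following bounds.

* The coefficient of $\partial^2z_\mu$ has $k$-th derivatives of size $O_{\eta_1}(\mu^{k-1-\delta})$ for all $k\ge0$.
* The $k$-th derivatives of $B_\mu^0$ are $O_R(\mu^{k+1-\delta})$ for all $k\ge0$.
* The coefficients in the bracket are $O(\eta_1)+O_{\eta_1}(\mu^{-\delta})$, by (4.8) and the definition of $b_*,\tilde b_*$. For $k\ge1$ their $k$-th derivatives are $O_{\eta_1}(\mu^{k-\delta})$.

By (F4) and (4.6),
$$\Big\|\sum_\mu(r_\mu+E_\mu)\Big\|_{H^{\sigma-1/2}}\le C\eta_1\|z\|_{H^{\sigma+1/2}}+C_{\eta_1}\|z\|_{H^{\sigma+1/2-\delta}}+C_RX\|\chi u'\|_{H^{\sigma+3/2}}.$$
By (5.1), $\|z\|_{L^2H^{\sigma+1/2}}\lesssim_RX$. Interpolation then gives $\|z\|_{L^2H^{\sigma+1/2-\delta}}\lesssim_RT^\delta X$. The last term occurs only in (II), where $\sigma+3/2=r+1/2-\delta$. The same argument applied to $u'$ gives $\|\chi u'\|_{L^2H^{\sigma+3/2}}\lesssim_RT^\delta$.

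Using (F2) for $\mathcal T$, we conclude that $\mathcal Tz+\sum_\mu(r_\mu+E_\mu)$ contributes at most $(C_R\eta_1+o(1))X^2$. Here $C_R$ does not depend on $\eta_1$. Fix $\eta_1$ so that also $C_R\eta_1\le\eta$.

**Step 4: the main term.** It remains to add the contribution of $\mathcal L^\sharp$ to the main term of Step 2. By the symbolic calculus, the sum is
$$\operatorname{Re}(\operatorname{Op}(d_1)v,v)+\operatorname{Re}(\operatorname{Op}(d_2)\bar v,v)+O_\eta(\|v\|_{H^\sigma}^2),\tag{7.3}$$
where, for large $\xi$,
$$d_1=|\xi|^{2\sigma+1}(V^\sharp a+\beta^\sharp a)+\pi|\xi|V_\infty a^R,\qquad d_2=-2|\xi|^{2\sigma+1}(a_{\rm odd}\,\tilde b^\sharp\cdot\theta-iH^\sharp n).$$
Only the even part of the second symbol appears, because $(\operatorname{Op}^w(c)\bar v,v)=0$ when $c$ is odd in $\xi$.

Put $d_3=d_1+|\xi|^{2\sigma+1}(\langle x\rangle^{-2}-2R^{-1/2}\langle x\rangle^{-3/2})$ for large $\xi$. By (6.2) and (6.3), $d_3\le-|d_2|$. Since $d_2$ is even, the matrix
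$$\begin{pmatrix}d_3(x,\xi)&d_2(x,\xi)\\\overline{d_2(x,\xi)}&d_3(x,-\xi)\end{pmatrix}$$
is nonpositive. Apply (F1) to the vector $(v,\bar v)$ and use (5.1). The time integral of (7.3) is then at most
$$-L^2+CR^{-1/2}X^2+o(1)X^2 .$$

Adding the four steps and using (7.2) proves (7.1). This completes the proof of Proposition 4.1. $\square$

## 8. Proof of the theorem

Take $T_0,\rho$ small enough for Proposition 4.1 with $\sigma\in\{\sigma_0,s,s+1,s'\}$, and let $\rho_0=\rho/2$. We will shrink them once more.

**Viscous solutions.** Let $\varepsilon>0$, $u_0\in\mathcal S$ and $f\in C^\infty([0,T];\mathcal S)$ satisfy the hypothesis of the theorem. The map $\mathcal N:H^{s+1}\to H^{s-1}$ is Lipschitz on bounded sets, and $e^{-\varepsilon t\Delta^2}$ gains two derivatives at the cost $(\varepsilon t)^{-1/2}$. So (4.1) has a local solution, which continues as long as its $H^{s+1}$ norm stays bounded. The usual parabolic estimates for derivatives and polynomial weights show that it lies in $C^1_t\mathcal S$.

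The quantity $X_r(u)$ depends continuously on the length of the time interval. As that length tends to zero, it tends to $\|u_0\|_{Z^r}\le M/2-3$.

Suppose $X_r(u)\le M$ on some interval. Proposition 4.1 gives $X_s(u)\le C$. Hence the frequencies above a fixed large $\Lambda$ contribute at most $1$ to $X_r(u)$. For each of the finitely many remaining $Q$, estimates (4.4), (4.7) and (2.3) give
$$[u_Q]\le\|P_Qu_0\|_{\ell_\lambda L^2}+o(1).$$
After shrinking $T_0$ and $\rho$, we conclude that $X_r(u)\le M/2$.

By continuity and the case $\sigma=s+1$ of Proposition 4.1, the solution exists on $[0,T]$. Uniformly in $\varepsilon$, it satisfies
$$X_r(u)\le M/2,\qquad X_s(u)\le C\mathcal D_s,\qquad X_{s'}(u)\le C\mathcal D_{s'} .\tag{8.1}$$

**Existence and higher regularity.** Approximate the data in $Z^s\times L^1Z^s$ by smooth data as above. If the data lie in $Z^{s'}\times L^1Z^{s'}$, approximate in that space. Let $u^l$ be the corresponding solutions with $\varepsilon=1/l$.

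They are bounded in $L^\infty H^s$, and $\partial_tu^l+if^l$ is bounded in $L^\infty H^{-2}$. A subsequence therefore converges in $C([0,T];H^r_{\rm loc})$ to a solution $u$ of (1.1). By the equation, along a further subsequence all the functions entering $e_Q$ converge almost everywhere. Fatou's lemma gives (8.1) for $u$.

Each $u_Q$ is continuous in time with values in $L^2$. Since $X_s(u)<\infty$, dominated convergence gives $u\in C([0,T];Z^s)$. The same argument applies with $s'$. This proves (1) and (4).

**Uniqueness.** Let $u'$ be another solution with the same data and $X_r(u')<\infty$. By dominated convergence, $X_r(u')$ is continuous in the length of the interval, with initial value $\|u_0\|_{Z^r}$. As long as it is at most $M$, Proposition 4.1(II) gives $u'=u$, and so it is in fact at most $M/2$. Hence $u'=u$ on $[0,T]$.

Now let $s>r+1$, and let $u'\in C([0,T];Z^s)$ be any solution. Apply (4.7) with $\tau=s$, and the $L^2$ energy inequality for (5.4), to $u'$. This gives $\|u_Q'\|_{\ell_\lambda L^\infty L^2}\lesssim\lambda^{1-s}$. We also have $\|u_Q'\|_{\ell_\lambda L^1L^2}\lesssim\lambda^{-s}$. By (2.3) and (4.4), $[u_Q']\lesssim\lambda^{1-s}$. Thus $X_r(u')<\infty$, which proves (2).

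**Continuity.** We use the Bona–Smith argument [18]. For large $\lambda$, let $u^{(\lambda)}$ be the solution with data $(S_\lambda u_0,S_\lambda f)$. Apply Proposition 4.1(II) to $u-u^{(\lambda)}$, and (8.1) to $u^{(\lambda)}$. With $d_{Q'}$ formed from $(u_0,f)$, this gives
$$\lambda^s\|u_Q\|_{\ell_\lambda L^\infty L^2}\lesssim\sum_{Q'}\min\big((\lambda/\mu)^{s-\sigma_0},(\mu/\lambda)^{s'-s}\big)\,\mu^sd_{Q'} .$$

Consider a sequence of data converging within the neighbourhood in the theorem. The last inequality holds for all $\lambda$ above a common threshold. By Young's inequality, the high-frequency tails of the solutions are uniformly small in $C([0,T];Z^s)$. Each fixed frequency piece converges, by Proposition 4.1(II). This proves (3). $\square$
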